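\documentclass[reqno,11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[pdfborder={0 0 0}]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mm}{\mathfrak m}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\CD}{{\sf CD}}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{Lipschitz light maps and rectifiability of $\CD(K,N)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

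\begin{document}
\maketitle

\begin{abstract}
We consider the rectifiability problem for $\CD(K,N)$ spaces, in every dimension and with no hypothesis on the tangent norms, on branching, or on uniqueness of tangents.

We prove that:
\begin{itemize}
\item[-] at almost every point, each blow-up of a Cheeger chart is either an isometry onto a normed space or constant on some nontrivial connected set;
\item[-] a Borel subset of a $\CD(K,N)$ space is rectifiable if and only if almost all of it is covered by countably many sets of finite Lipschitz dimension;
\item[-] charts of dimension $k>N-1$ are rectifiable, and so are charts of dimension $k$ on which the measure has positive and finite $s$-densities for some $s<k+1$.
\end{itemize}
Whether every $\CD(K,N)$ space is rectifiable is not decided here.
\end{abstract}

\textbf{Keywords}: curvature-dimension condition, rectifiability, Lipschitz dimension.\\

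\textbf{MSC2020}: 53C23, 30L99, 28A75, 49Q22
\tableofcontents

\section{Introduction}
A space $(X,\d,\mm)$ satisfying the condition $\CD(K,N)$ of Lott--Villani and Sturm (\cite{LV}, \cite{St}), with $N<\infty$, is locally doubling and supports a Poincar\'e inequality (\cite{Ra1}, \cite{Ra2}). By Cheeger's theorem \cite{Ch} it is covered, up to a null set, by charts $(U,\varphi)$, with $\varphi:X\to\R^k$, in which Lipschitz functions are almost everywhere differentiable.

One of the main open problems about these spaces (see \cite{MMR}, \cite{MR}) is whether they are rectifiable, that is, whether the charts can be cut into pieces on which $\varphi$ is bi-Lipschitz. Doubling and a Poincar\'e inequality do not suffice, and there are two classical families of counterexamples. In a Carnot group the fibres of $\varphi$ are connected and are generated by commutators. In the spaces of Laakso \cite{La} and the inverse limits of Cheeger and Kleiner \cite{CK3} the fibres are Cantor sets, and the space is made of sheets glued together at all scales.

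For $\RCD(K,N)$ spaces the problem was solved by Mondino and Naber \cite{MN} by means of the splitting theorem, which is not available in general. For arbitrary $\CD(K,N)$ spaces, rectifiability is known under each of the following further hypotheses.
\begin{itemize}
\item[a)] The space embeds bi-Lipschitzly in a Euclidean space, or in a Banach space with the Radon--Nikod\'ym property (\cite{Ch}, \cite{CK1}, \cite{CES}).
\item[b)] On each chart of dimension $k$ the measure has positive and finite $k$-densities (\cite{BL}).
\item[c)] The measure has finite $N$-density (\cite{Li}).
\item[d)] The measure has positive and finite $s$-densities for some $s$, and tangents are almost everywhere unique (\cite{MMR}, \cite{MR}).
\end{itemize}
Curvature plays no role in (a) and (b) beyond providing the charts. Result (d) rests on the recent theorem of Magnabosco and Rossi \cite{MR} that no non-abelian sub-Finsler Carnot group is a $\CD(K,N)$ space. It thus disposes of the first family of examples, whatever the norm.

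\bigskip

In this paper we rule out the mechanism behind the second family, again for all norms and in all dimensions. The basic statement is Theorem \ref{thm:fibres}: at almost every point, each fibre of each blow-up of a chart either is compact and connected or has only unbounded components.

The first consequence is a characterization of rectifiability in terms of the Lipschitz dimension of Cheeger and Kleiner \cite{CK2} (Theorem \ref{thm:light}):
\begin{quote}
\emph{A Borel subset of a $\CD(K,N)$ space is rectifiable if and only if, up to a null set, it is a countable union of Borel sets admitting Lipschitz light maps into Euclidean spaces.}
\end{quote}
So the Euclidean embedding in (a) can be replaced by a map which, a priori, may have uncountable fibres. No density bound is assumed, and uniqueness of tangents is part of the conclusion.

\medskip

The second consequence is a dimension gap (Theorem \ref{thm:gap}):
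\begin{quote}
\emph{A chart of dimension $k$ in a $\CD(K,N)$ space is rectifiable if $N<k+1$. For any $N$, it is rectifiable if the measure has positive and finite $s$-densities on it for some $s<k+1$.}
\end{quote}
The cases $N=k$ and $s=k$ are essentially those of (b) and (c). What is new is the whole interval $(k,k+1)$. Products of Laakso spaces with $\R^{k-1}$ realize every $s$ in this interval and have finite Lipschitz dimension, so neither theorem holds for doubling spaces with a Poincar\'e inequality.

We stress that this is not a full solution of the rectifiability problem. Our argument says nothing about blow-ups with nontrivial connected fibres, see Remark \ref{rem:open}.

\bigskip

The proof runs as follows. A compact open piece of a fibre extends to a separated piece of the blow-up lying over a ball of $\R^k$, and over the boundary of the largest such ball this piece touches its complement. We subtract an affine function of $\varphi$ from the cost $\d^2/2t$, so that the lines in one direction $v$ become free, and we let $u_t$ be the cost of reaching a point from the separated piece in time $t$. Convexity of the entropy implies that the optimal starting points can be chosen with density at most one. This gives a Caccioppoli inequality, and its iteration shows that near the contact point the measure of $\{0<u_1<s\}$ decays faster than any power of $s$. That is incompatible with doubling.

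Several ingredients have close relatives in the literature. Second order information on the dual norm at a well chosen covector is also the starting point of \cite{MR}. Proposition \ref{prop:feet} is a Lagrangian form of the propagation of Laplacian bounds by the Hopf--Lax semigroup, used on $\RCD$ spaces in \cite{MS}. Its passage from entropy bounds to density bounds is in the spirit of \cite{Ra2}. The iteration is De Giorgi's. Deducing rectifiability from the injectivity of blow-ups of charts is a known strategy, see for instance \cite{DK}.

\section{Preliminaries}

\subsection{The curvature-dimension condition}
All metric measure spaces $(X,\d,\mm)$ in this paper are complete, separable and geodesic, and have more than one point. The measure is Borel, finite on bounded sets and of full support. Geodesics have constant speed, and $e_t$ denotes the evaluation of a curve at time $t$.

For a finite measure $\mu=\rho\mm$ we put $\Ent(\mu):=\int\rho\log\rho\,\d\mm$, and $\Ent(\mu):=+\infty$ if $\mu\not\ll\mm$.

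\begin{definition}[$\CD(K,\infty)$ spaces]
The space $(X,\d,\mm)$ is $\CD(K,\infty)$ if any two measures $\mu_0,\mu_1\in\mathcal P_2(X)$ of finite entropy are joined by a $W_2$-geodesic $(\mu_t)$ such that
\[
\Ent(\mu_t)\le(1-t)\Ent(\mu_0)+t\Ent(\mu_1)-\tfrac K2t(1-t)W_2^2(\mu_0,\mu_1),\qquad\forall t\in[0,1].
\]
\end{definition}
Every $W_2$-geodesic has the form $\mu_t=(e_t)_\sharp\Pi$, where $\Pi$ is a measure on geodesics and $(e_0,e_1)_\sharp\Pi$ is an optimal coupling. We shall freely replace $[0,1]$ by another interval.

Most of our results only need the following.
\begin{assumption}\label{ass}
The space $(X,\d,\mm)$ is $\CD(K,\infty)$ for some $K\in\R$, and for every $R>0$ there is $C$ such that $\mm(B_{2r}(x))\le C\mm(B_r(x))$ for all $x\in X$ and $r\le R$.
\end{assumption}
Every $\CD(K,N)$ space with $N<\infty$ satisfies Assumption \ref{ass} (\cite{St}, \cite{Vi}). The only further property of such spaces that we use is the Bishop--Gromov inequality.

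If $\mm$ is doubling at all scales, then $X$ is proper and there is $Q$ such that
\begin{equation}\label{eq:doub}
\mm(B_r(x))\ge c\,r^Q,\qquad\forall r\le1,
\end{equation}
with $c>0$ uniform for $x$ in bounded sets. Moreover, for any $o\in X$ the measure $e^{-\d(\cdot,o)}\mm$ is finite. Taking the relative entropy with respect to it, we see that on probability measures
\begin{equation}\label{eq:lsc}
\mu\mapsto\Ent(\mu)+\int\d(\cdot,o)\,\d\mu\quad\text{is bounded below and weakly lower semicontinuous.}
\end{equation}

We shall need the case $K=0$, $N=\infty$ of a theorem of Rajala.
\begin{theorem}[Bounded interpolation, \cite{Ra2}]\label{thm:rajala}
In a proper $\CD(0,\infty)$ space, let $\mu_0,\mu_1\le M\mm$ be probability measures with bounded support. Then they are joined by a $W_2$-geodesic with $\mu_t\le M\mm$ for every $t$.
\end{theorem}

\subsection{Charts and blow-ups}
A \emph{chart of dimension $k$} is a pair $(U,\varphi)$, with $U\subset X$ Borel of positive measure and $\varphi:X\to\R^k$ Lipschitz, having the following property. For every Lipschitz $f:X\to\R$ and $\mm$-a.e.\ $x\in U$ there is a unique linear map $Df(x):\R^k\to\R$ with
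\[
f(y)=f(x)+Df(x)(\varphi(y)-\varphi(x))+o(\d(x,y)).
\]
Under Assumption \ref{ass} a local Poincar\'e inequality holds (\cite{Ra1}, \cite{Ra2}). Hence by \cite{Ch} countably many charts cover almost all of $X$. By \cite{DMR}, every chart satisfies
\begin{equation}\label{eq:dmr}
\varphi_\sharp(\mm|_U)\ll\mathcal L^k.
\end{equation}

A \emph{blow-up} at $x\in U$ is a pointed measured Gromov--Hausdorff limit $Y$ of
\[
\big(X,\ r_j^{-1}\d,\ \mm(B_{r_j}(x))^{-1}\mm,\ x\big),\qquad r_j\downarrow0,
\]
together with a limit $\hat\varphi:Y\to\R^k$ of the maps $r_j^{-1}(\varphi-\varphi(x))$. Every sequence of scales has a subsequence along which these limits exist. The space $Y$ is geodesic and doubling at all scales, and it is $\CD(0,\infty)$ by stability (\cite{Vi}, \cite{GMS}).

\begin{definition}[Ruled spaces]\label{def:ruled}
Let $V$ be a finite dimensional normed space, $(Y,\d,\mm)$ a proper metric measure space and $\varphi:Y\to V$ a $1$-Lipschitz map. For $v\in V$, a \emph{$v$-line} is a $\|v\|$-Lipschitz curve $\gamma:\R\to Y$ with $\varphi(\gamma_t)=\varphi(\gamma_0)+tv$ for all $t$.

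We say that $(Y,\varphi)$ is \emph{ruled over $V$} if for every $v\in V$ there is a Borel measure $\eta^v$ on the set of $v$-lines such that $(e_t)_\sharp\eta^v=\mm$ for all $t\in\R$.
\end{definition}

\begin{theorem}[Cheeger--Kleiner--Schioppa \cite{CKS}]\label{thm:cks}
Let $X$ satisfy Assumption \ref{ass} and let $(U,\varphi)$ be a chart of dimension $k$. For $\mm$-a.e.\ $x\in U$ there is a norm $\|\cdot\|_x$ on $\R^k$ such that every blow-up $(Y,\hat\varphi)$ at $x$ is ruled over $(\R^k,\|\cdot\|_x)$.
\end{theorem}
This is the blow-up theorem stated in the introduction of \cite{CKS}, which is local in nature. It is shown there that $\hat\varphi$ is $1$-Lipschitz and that, for each unit vector $v$, the measure of $Y$ has the form $\int\HH^1|_\gamma\,\d P(\gamma)$ with $P$ a measure on $v$-lines. One then takes $\eta^v:=\iint\delta_{\gamma(s+\cdot)}\,\d s\,\d P(\gamma)$, and for other $v$ one rescales time.

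We record two elementary properties of ruled spaces. Since $\mm$ has full support, the Arzel\`a--Ascoli theorem gives a $v$-line through \emph{every} point. Thus segments of $V$ can be lifted from any starting point, and
\begin{equation}\label{eq:subm}
\dist(y,\varphi^{-1}(a))=\|\varphi(y)-a\|,\qquad\forall y\in Y,\ a\in V.
\end{equation}
Also, for $\tau>0$ the conditional law of $\gamma_0$ given $\gamma_\tau$ under $\eta^v$ is a Markov kernel which preserves $\mm$. We refer to it as \emph{flowing back for time $\tau$}. By Jensen's inequality it does not increase the entropy.

\subsection{Rectifiability and Lipschitz dimension}
\begin{definition}[Rectifiable sets]
A Borel set $S\subset X$ is \emph{rectifiable} if, up to an $\mm$-null set, it is a countable union of Borel sets $S_i$ such that $S_i$ is bi-Lipschitz equivalent to a subset of $\R^{k_i}$ and $\mm|_{S_i}\ll\HH^{k_i}$. If all the $k_i$ equal $k$, we call $S$ \emph{$k$-rectifiable}.
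\end{definition}

An \emph{$r$-chain} is a finite sequence of points in which consecutive points are at distance at most $r$.
\begin{definition}[Lipschitz light maps, \cite{CK2}]\label{def:light}
A Lipschitz map $f:S\to\R^n$ is \emph{Lipschitz light} if there is $C$ such that, for every $r>0$, every $r$-chain $P\subset S$ with $\diam f(P)\le r$ satisfies $\diam P\le Cr$. The least $n$ for which such a map exists is the \emph{Lipschitz dimension} of $S$.
\end{definition}
Bi-Lipschitz embeddings are Lipschitz light. The Laakso-type inverse limits of \cite{CK2} have Lipschitz dimension one. Finite products of spaces of finite Lipschitz dimension again have finite Lipschitz dimension, while non-abelian Carnot groups have infinite Lipschitz dimension (\cite{Da}).

\section{The results}

\subsection{Transport from a separated piece}\label{se:transport}
In this subsection and the next, $(Y,\d,\mm)$ is a $\CD(0,\infty)$ space, doubling at all scales, and $(Y,\varphi)$ is ruled over a normed space $(V,\|\cdot\|)$ of dimension $k\ge1$. We fix a Euclidean norm $|\cdot|\ge\|\cdot\|$ on $V$ and use it to identify $V$ with its dual. Open Euclidean balls are denoted by $D_r(a)$.

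Put $h(p):=\frac12\|p\|_*^2$. We call $p$ \emph{good} if $h$ is differentiable at $p$ and, with $v:=\nabla h(p)$, there is $\Lambda>0$ such that
\begin{equation}\label{eq:good}
h(p+q)\le h(p)+q\cdot v+\tfrac\Lambda2|q|^2,\qquad\forall q.
\end{equation}
Almost every $p$ is good, by Alexandrov's theorem and the quadratic growth of $h$. By homogeneity, positive multiples of a good $p$ are good.

Fix a good $p$, with its $v$ and $\Lambda$. For $t>0$ define the cost
\[
c_t(x,y):=\frac{\d^2(x,y)}{2t}-p\cdot\big(\varphi(y)-\varphi(x)\big)+t\,h(p).
\]
\begin{lemma}\label{le:cost}
The following hold.
\begin{itemize}
\item[i)] $c_t(x,y)\ge|\varphi(y)-\varphi(x)-tv|^2/(2\Lambda t)$. In particular $c_t\geq 0$.
\item[ii)] $c_t(\gamma_0,\gamma_t)=0$ for every $v$-line $\gamma$.
\item[iii)] $c_{s+t}(x,z)\le c_s(x,y)+c_t(y,z)$, with equality if $x,y,z$ are the positions of a geodesic at times $0,s,s+t$.
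\end{itemize}
\end{lemma}
\begin{proof}
For $b\in V$ and any $q$, Young's inequality and \eqref{eq:good} give
\[
\tfrac12\|b\|^2-p\cdot b+h(p)\ge q\cdot b-h(p+q)+h(p)\ge q\cdot(b-v)-\tfrac\Lambda2|q|^2.
\]
Take $b=(\varphi(y)-\varphi(x))/t$ and $q=(b-v)/\Lambda$. Since $\varphi$ is $1$-Lipschitz, we get (i). Item (ii) is the identity $\frac12\|v\|^2+h(p)=p\cdot v$. Item (iii) holds for $\d^2/2t$, and the other terms are additive.
\end{proof}

Now fix $a_0\in V$, $r>0$ and a set $A_0$ such that
\begin{equation}\label{eq:piece}
\text{$A_0$ is a nonempty, compact and relatively open subset of $\varphi^{-1}(\bar D_{2r}(a_0))$.}
\end{equation}
Then $O:=A_0\cap\varphi^{-1}(D_{2r}(a_0))$ is open in $Y$, and $A_0$ has distance $\delta_0\in(0,\infty]$ from its complement in $\varphi^{-1}(\bar D_{2r}(a_0))$. Put $\eps_0:=\frac12\min\{\delta_0,r^2/(2\Lambda)\}$ and, for $t\in(0,1]$,
\[
u_t(y):=\min_{x\in A_0}c_t(x,y),\qquad K_t:=\big\{y:\ u_t(y)\le\eps_0,\ |\varphi(y)-tv-a_0|\le r\big\}.
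\]
The function $u_t(y)$ is non-negative, jointly continuous, and Lipschitz in $y$ on bounded sets. Since
\begin{equation}\label{eq:growth}
c_t(x,y)\ge\frac{\d^2(x,y)}{2t}-\|p\|_*\d(x,y),
\end{equation}
the sets $K_t$ are compact and lie in a bounded set independent of $t$. The set of optimal pairs
\[
\Gamma_t:=\{(x,y)\in A_0\times K_t:\ c_t(x,y)=u_t(y)\}
\]
is compact too.

The next lemma is the place where the convexity of the entropy and the openness in \eqref{eq:piece} are used together.

\begin{lemma}\label{le:entropy}
Let $t\in(0,1]$ and let $\nu$ be a finite measure on $K_t$ with bounded density. Then there is a measure on $\Gamma_t$ whose second marginal is $\nu$ and whose first marginal $\mu$ satisfies $\Ent(\mu)\le\Ent(\nu)$.
\end{lemma}
\begin{proof}
By scaling we may assume that $\nu$ is a probability measure. Constants below may depend on $t$ and $\nu$, but not on the parameter $\lambda$.

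\medskip\noindent{\bf Step 1: a penalized problem.} On $Y\times K_t$ consider the continuous function
\[
g(x,y):=\dist(x,A_0)+c_t(x,y)-u_t(y).
\]
It is non-negative for $x\in O$. If $x\notin O$ there are two cases. If $|\varphi(x)-a_0|\ge2r$, then $c_t(x,y)\ge r^2/(2\Lambda)$ by Lemma \ref{le:cost}. Otherwise $\dist(x,A_0)\ge\delta_0$. In both cases $g(x,y)\ge\eps_0$. Together with \eqref{eq:growth}, this shows that
\begin{equation}\label{eq:gap}
g\ge0,\qquad\{g=0\}=\Gamma_t,\qquad \d(x,y)+t\|v\|\le C_1\,g(x,y)\quad\text{for }x\notin O.
\end{equation}

Let $\pi$ be a probability measure on $Y\times K_t$ with second marginal $\nu$ and first marginal $\mu\in\mathcal P_2(Y)$. Put
\[
G(\pi):=\int g\,\d\pi,\qquad E(\pi):=\Ent(\mu)-\Ent(\nu),\qquad\Psi(\lambda):=\min_\pi\big(G(\pi)+\lambda E(\pi)\big),
\]
for $\lambda\in(0,1)$. The minimum exists by \eqref{eq:lsc}, because $g(x,y)-\lambda\d(x,o)$ is continuous, bounded below and grows quadratically in $x$. For the same reasons
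\begin{equation}\label{eq:below}
E(\pi)\ge-C(1+G(\pi)).
\end{equation}
The function $\Psi$ is concave. Where it is differentiable, $\Psi'(\lambda)=E(\pi)$ for any minimizer $\pi$.

Choose a Borel map $y\mapsto x(y)$ with $(x(y),y)\in\Gamma_t$, and couple $y$ with the normalized restriction of $\mm$ to $B_\lambda(x(y))$. For this competitor $G\le C\lambda$, and by \eqref{eq:doub} the first marginal has density at most $C\lambda^{-Q}$. Hence
\begin{equation}\label{eq:small}
\Psi(\lambda)\le C\lambda(1+|\log\lambda|).
\end{equation}

\medskip\noindent{\bf Step 2: a differential inequality.} Take a minimizer, with first marginal $\mu$. Let $\Pi$ be a measure on geodesics $\gamma:[0,t]\to Y$ which joins $\mu$ to $\nu$ and realizes the $\CD(0,\infty)$ inequality. For fixed marginals, the functional depends on the coupling only through $\int\d^2(x,y)$. Therefore $\pi:=(e_0,e_t)_\sharp\Pi$ is a minimizer as well.

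For $\tau\in(0,t)$ we build a competitor. Pick $\gamma$ according to $\Pi$, let $x'$ be obtained from $\gamma_\tau$ by flowing back along $\eta^v$ for time $\tau$, and let $\pi_\tau$ be the law of $(x',\gamma_t)$. This is well defined because $(e_\tau)_\sharp\Pi\ll\mm$. The law of $x'$ has entropy at most $\Ent((e_\tau)_\sharp\Pi)$, so that
\[
E(\pi_\tau)\le\big(1-\tfrac\tau t\big)E(\pi).
\]
By Lemma \ref{le:cost},
\[
c_t(x',\gamma_t)\le c_\tau(x',\gamma_\tau)+c_{t-\tau}(\gamma_\tau,\gamma_t)=c_{t-\tau}(\gamma_\tau,\gamma_t)\le c_t(\gamma_0,\gamma_t).
\]
Moreover $\d(x',\gamma_0)\le\tau\ell(\gamma)$, where $\ell(\gamma):=\d(\gamma_0,\gamma_t)/t+\|v\|$. The function $\dist(\cdot,A_0)$ is $1$-Lipschitz and vanishes on $O$. Therefore
\[
G(\pi_\tau)\le G(\pi)+\tau\int_{\{\dist(\gamma_0,Y\setminus O)\le\tau\ell(\gamma)\}}\ell\,\d\Pi.
\]
Use the minimality of $\pi$, divide by $\tau$ and let $\tau\downarrow0$. Since $O$ is open, dominated convergence and \eqref{eq:gap} give
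\[
\lambda E(\pi)\le t\int_{\{\gamma_0\notin O\}}\ell\,\d\Pi\le C_1G(\pi)=C_1\big(\Psi(\lambda)-\lambda E(\pi)\big).
\]
Thus $\lambda\Psi'(\lambda)\le\theta\Psi(\lambda)$ for a.e.\ $\lambda$, where $\theta:=C_1/(1+C_1)<1$.

\medskip\noindent{\bf Step 3: removing the penalization.} By Step 2 the function $\lambda^{-\theta}\Psi(\lambda)$ is non-increasing. By \eqref{eq:small} its limit as $\lambda\downarrow0$ is at most $0$. Hence $\Psi\le0$ on $(0,1)$.

Minimizers $\pi^\lambda$ therefore satisfy $0\le G(\pi^\lambda)\le-\lambda E(\pi^\lambda)$. So $E(\pi^\lambda)\le0$, and \eqref{eq:below} gives $G(\pi^\lambda)\to0$ as $\lambda\downarrow0$. In particular the second moments are bounded. Along a subsequence, $\pi^\lambda$ converges weakly to some $\pi$, with convergence of first moments. Then $G(\pi)=0$, so $\pi$ is concentrated on $\Gamma_t$, and $E(\pi)\le0$ by \eqref{eq:lsc}.
\end{proof}

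We now turn the entropy bound into a density bound. It is essential for what follows that the constant at time $0$ is exactly one.

\begin{proposition}[Optimal geodesics do not concentrate]\label{prop:feet}
For every $t\in(0,1]$ there is a finite measure $\Pi$ on geodesics $\gamma:[0,t]\to Y$ such that $(\gamma_0,\gamma_t)\in\Gamma_t$ for $\Pi$-a.e.\ $\gamma$, and
\[
(e_t)_\sharp\Pi=\mm|_{K_t},\qquad(e_s)_\sharp\Pi\le\mm\quad\forall s\in[0,t].
\]
\end{proposition}
\begin{proof}
We may assume $\mm(K_t)>0$. Among the measures on the compact set $\Gamma_t$ with second marginal $\mm|_{K_t}$, let $\pi$ minimize the entropy of the first marginal. By Lemma \ref{le:entropy} the minimum is finite, so this marginal has the form $\rho\mm$. We claim that $\rho\le1$ a.e.

Suppose instead that $S:=\{\rho\ge\alpha\}$ has positive measure for some $\alpha>1$. Let $\pi'$ be the restriction of $\pi$ to $S\times K_t$. Its mass is $\beta\ge\alpha\mm(S)$, and its second marginal $\nu'$ satisfies $\nu'\le\mm$, so that $\Ent(\nu')\le0$. Lemma \ref{le:entropy} gives a measure $\pi''$ on $\Gamma_t$ with second marginal $\nu'$ and first marginal of non-positive entropy. By Jensen's inequality, a measure of mass $\beta$ concentrated on $S$ has entropy at least $\beta\log(\beta/\mm(S))>0$. Hence the restriction $\hat\pi$ of $\pi''$ to $(Y\setminus S)\times K_t$ is not zero.

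Write the second marginal of $\hat\pi$ as $f\nu'$, with $0\le f\le1$. For $\tau\in[0,1]$ the measure $\pi+\tau(\hat\pi-f(y)\pi')$ is a competitor. Its first marginal has density $\rho+\tau(\rho_+-\rho_-)$, where $\rho_+$ and $\rho_-$ have the same positive integral, $\rho_+=0$ on $S$ and $\rho_-=0$ off $S$. The entropy is finite and convex in $\tau$. By monotone convergence its right derivative at $0$ is
\[
\int\rho_+\log\rho\,\d\mm-\int\rho_-\log\rho\,\d\mm\ \in[-\infty,0).
\]
This contradicts minimality, and the claim follows.

Apply Theorem \ref{thm:rajala} to the normalizations of $\rho\mm$ and $\mm|_{K_t}$. We get a measure $\Pi$ on geodesics, joining these two measures optimally, with all time marginals bounded by $\mm$. Optimality gives
\[
\int\big(c_t(\gamma_0,\gamma_t)-u_t(\gamma_t)\big)\,\d\Pi\le\int\big(c_t(x,y)-u_t(y)\big)\,\d\pi=0.
\]
The first integrand is non-negative because $\gamma_0\in A_0$, so it vanishes $\Pi$-a.e.
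\end{proof}

We compare these geodesics with the $v$-lines to get a Caccioppoli inequality. Its main feature is that the set $\{u_s=0\}$ does not appear on the right-hand side.

\begin{lemma}\label{le:cacc}
Let $\chi:V\to[0,1]$ be Lipschitz for $|\cdot|$ and zero outside $D_r(a_0)$, and put $\chi_t(y):=\chi(\varphi(y)-tv)$. Then for $\sigma\in(0,\eps_0]$ and $t\in(0,1]$ we have
\begin{equation}\label{eq:cacc}
\int_{\{0<u_t<\sigma\}}\chi_t^2\,(\sigma-u_t)\,\d\mm\le2\Lambda\sigma^2\Lip(\chi)^2\int_0^t\mm\big(\{0<u_s<\sigma,\ \chi_s>0\}\big)\,\d s.
\end{equation}
\end{lemma}
\begin{proof}
Consider the finite quantities
\[
I_t:=\int\chi_t^2\,(\sigma-u_t)^+\,\d\mm,\qquad I_0:=\sigma\int_{A_0}\chi_0^2\,\d\mm.
\]
If $\gamma$ is a $v$-line with $\gamma_0\in A_0$, then $u_t(\gamma_t)=0$ and $\chi_t(\gamma_t)=\chi_0(\gamma_0)$. Integrating with respect to $\eta^v$ we get
\[
\int_{\{u_t=0\}}\chi_t^2\,\d\mm\ge\int_{A_0}\chi_0^2\,\d\mm.
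\]
Hence the left-hand side of \eqref{eq:cacc} is at most $I_t-I_0$.

Let $\Pi$ be given by Proposition \ref{prop:feet}. For a geodesic with $(\gamma_0,\gamma_t)\in\Gamma_t$ put
\[
w(s):=c_s(\gamma_0,\gamma_s),\qquad w(0):=0,\qquad f(s):=\chi_s(\gamma_s).
\]
These functions are Lipschitz on $[0,t]$. The integrand of $I_t$ vanishes outside $K_t$, and $(e_0)_\sharp\Pi\le\mm|_{A_0}$. Therefore
\begin{equation}\label{eq:ends}
I_t-I_0\le\int\Big(f(t)^2(\sigma-w(t))^+-f(0)^2\sigma\Big)\,\d\Pi=\iint_0^t\big(f^2(\sigma-w)^+\big)'\,\d s\,\d\Pi.
\end{equation}

We have $w(s)=u_s(\gamma_s)$ for $0<s<t$. Indeed $u_s(\gamma_s)\le w(s)$ by definition, while Lemma \ref{le:cost}(iii) gives
\[
w(s)+c_{t-s}(\gamma_s,\gamma_t)=u_t(\gamma_t)\le u_s(\gamma_s)+c_{t-s}(\gamma_s,\gamma_t).
\]
Next, Lemma \ref{le:cost}(i) on short subintervals gives $|(\varphi\circ\gamma)'-v|^2\le2\Lambda w'$ a.e., and so
\[
|f'|\le\Lip(\chi)\sqrt{2\Lambda w'}\qquad\text{a.e.}
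\]
In particular $w'=f'=0$ a.e.\ on $\{w=0\}$. The derivative of $f^2(\sigma-w)^+$ thus vanishes a.e.\ on $\{w=0\}$. It also vanishes a.e.\ on $\{w\ge\sigma\}\cup\{f=0\}$. At a.e.\ other time it is at most
\[
2\sigma\Lip(\chi)\sqrt{2\Lambda}\,f\sqrt{w'}-f^2w'\le2\Lambda\sigma^2\Lip(\chi)^2.
\]
Insert this in \eqref{eq:ends} and use $(e_s)_\sharp\Pi\le\mm$.
\end{proof}

The outcome of this subsection is a strong minimum principle for $u_1$.
\begin{proposition}\label{prop:strong}
If $\varphi(z)=a_0+v$ and $u_1(z)=0$, then $u_1$ vanishes in a neighbourhood of $z$.
\end{proposition}
\begin{proof}
For $0<\sigma\le\eps_0$ and $0<\varrho\le r$ let
\[
M(\sigma,\varrho):=\sup_{0<t\le1}\mm\big(\{0<u_t<\sigma,\ |\varphi-tv-a_0|<\varrho\}\big).
\]
This is at most $M(\eps_0,r)$, which is finite because the sets $K_t$ are uniformly bounded. Apply Lemma \ref{le:cacc} with $\chi=1$ on $D_{\varrho/2}(a_0)$, $\chi=0$ outside $D_\varrho(a_0)$ and $\Lip(\chi)=2/\varrho$. We obtain
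\[
M(\sigma/2,\varrho/2)\le16\Lambda\,\sigma\varrho^{-2}M(\sigma,\varrho).
\]
Fix an integer $n>Q$, with $Q$ as in \eqref{eq:doub}, and iterate $n$ times. There is $C_n$ such that
\begin{equation}\label{eq:decay}
M(s,2^{-n}r)\le C_n\,s^n,\qquad\forall s\in(0,2^{-n}\eps_0].
\end{equation}

Choose $\delta>0$ with $\varphi(B_{2\delta}(z))\subset D_{2^{-n}r}(a_0+v)$, and let $L>0$ be a Lipschitz constant for $u_1$ on $B_{2\delta}(z)$. Suppose that $u_1(y)>0$ for some $y\in B_\delta(z)$. For every small $s$, a geodesic from $z$ to $y$ contains a point $y_s$ with $u_1(y_s)=s/2$. The ball $B_{s/(2L)}(y_s)$ lies in $B_{2\delta}(z)\cap\{0<u_1<s\}$. By \eqref{eq:doub} we get $M(s,2^{-n}r)\ge c\,s^Q$, which contradicts \eqref{eq:decay} as $s\downarrow0$.
\end{proof}

\subsection{The fibres of a ruled space}
We keep the hypotheses on $(Y,\varphi)$. The following topological lemma produces a point to which Proposition \ref{prop:strong} can be applied.

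\begin{lemma}\label{le:contact}
Suppose that $Z:=\varphi^{-1}(0)$ has a compact, relatively open subset $Z_0$ with $\emptyset\ne Z_0\ne Z$. Then there are $R>0$, a partition of $\varphi^{-1}(D_R(0))$ into open sets $A,A'$ with $A$ bounded, and a point $z\in\bar A\cap\bar{A'}$ with $|\varphi(z)|=R$.
\end{lemma}
\begin{proof}
Call $\varrho>0$ \emph{admissible} if $\varphi^{-1}(D_\varrho(0))$ has a partition into open sets $A_\varrho,A'_\varrho$ with $A_\varrho\cap Z=Z_0$. By \eqref{eq:subm}, every $\varrho\le\frac12\dist(Z_0,Z\setminus Z_0)$ is admissible: intersect $\varphi^{-1}(D_\varrho(0))$ with the open $\varrho$-neighbourhoods of $Z_0$ and of $Z\setminus Z_0$.

Each $y\in\varphi^{-1}(D_\varrho(0))$ is joined to $Z$ by a lift of the segment from $\varphi(y)$ to $0$. This lift has length less than $\varrho$ and stays in one of the two sets. Hence the partition is unique, the partitions for different radii are compatible, and $A_\varrho$ lies in the $\varrho$-neighbourhood of $Z_0$. Let $R$ be the supremum of the admissible radii. It is finite because $Y$ is connected, and by taking unions we see that it is admissible. Put $A:=A_R$ and $A':=A'_R$.

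If $\delta:=\dist(A,A')$ were positive, the open $\delta/2$-neighbourhoods of $A$ and $A'$ would be disjoint. By \eqref{eq:subm} they would cover $\varphi^{-1}(D_{R+\delta/2}(0))$, against the maximality of $R$. So $\delta=0$, and since $\bar A$ is compact there is $z\in\bar A\cap\bar{A'}$. This point belongs to neither of the disjoint open sets $A,A'$. Thus $|\varphi(z)|=R$.
\end{proof}

We can now describe the fibres.
\begin{theorem}\label{thm:fibres}
Let $Y$ be a doubling $\CD(0,\infty)$ space and let $(Y,\varphi)$ be ruled over a normed space $V$ of dimension $k$. Then each fibre of $\varphi$ either is compact and connected or has only unbounded components. Moreover, exactly one of the following holds:
\begin{itemize}
\item[i)] $\varphi$ is an isometry onto $V$ and $\varphi_\sharp\mm$ is a multiple of $\mathcal L^k$;
\item[ii)] some fibre contains a connected set with more than one point, and $\HH^{k+1}(Y)>0$.
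\end{itemize}
\end{theorem}
\begin{proof}\ \\
\noindent{\bf Step 1: no fibre has a proper nonempty compact open subset.} Suppose that one does. After translating $\varphi$, let $R,A,A',z$ be as in Lemma \ref{le:contact}.

Choose good covectors $p_j\to\varphi(z)$. The vectors $\nabla h(p_j)$ are bounded and $p_j\cdot\nabla h(p_j)=\|p_j\|_*^2$. Hence $\varphi(z)\cdot\nabla h(p_j)>0$ for large $j$. Fix such a $j$ and let $p$ be a small positive multiple of $p_j$. Then $p$ is good and, with $v=\nabla h(p)$,
\[
a_0:=\varphi(z)-v\in D_R(0).
\]
Pick $r>0$ with $\bar D_{2r}(a_0)\subset D_R(0)$ and put $A_0:=A\cap\varphi^{-1}(\bar D_{2r}(a_0))$. This set satisfies \eqref{eq:piece}; it is nonempty because segments of $D_R(0)$ lift inside $A$. Let $u_t$ be the corresponding function of Section \ref{se:transport}.

Let $y\in A\cup A'$ satisfy $|\varphi(y)-\varphi(z)|<2r$. By convexity, the segment from $\varphi(y)-v$ to $\varphi(y)$ lies in $D_R(0)$.
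\begin{itemize}
\item[-] Suppose $y\in A$. A $v$-line with $\gamma_1=y$ stays in $A$ during $[0,1]$. Hence $\gamma_0\in A_0$ and $u_1(y)=0$.
\item[-] Suppose $y\in A'$. Then $u_1(y)>0$. Otherwise $c_1(x,y)=0$ for some $x\in A_0$. By Lemma \ref{le:cost}, a geodesic $\gamma$ from $x$ to $y$ would satisfy $\varphi(\gamma_s)=\varphi(x)+sv$ for all $s\in[0,1]$. It would then join $A$ to $A'$ inside $\varphi^{-1}(D_R(0))$, which is impossible.
\end{itemize}
Since $z\in\bar A$, the first case gives $u_1(z)=0$. Since $z\in\bar{A'}$, the second shows that $u_1$ is positive at points arbitrarily close to $z$. This contradicts Proposition \ref{prop:strong}.

\medskip\noindent{\bf Step 2: components.} Suppose that a fibre $Z$ has a bounded, hence compact, component. In a locally compact Hausdorff space, a compact component is contained in a compact open set. By Step 1 this set is $Z$, so $Z$ is compact. Step 1 then also shows that $Z$ is connected. In particular, every fibre with more than one point contains a connected set with more than one point.

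\medskip\noindent{\bf Step 3: the alternative.} If $\varphi$ is injective, it is an isometry onto $V$ by \eqref{eq:subm}. The measures $\eta^v$ show that $\varphi_\sharp\mm$ is translation invariant, so (i) holds.

Otherwise some fibre $\varphi^{-1}(a)$ has two points. By \eqref{eq:subm} so does $\varphi^{-1}(b)$ for all $b$ near $a$. By Step 2 each of these fibres contains a nontrivial connected set, and so has positive $\HH^1$ measure. Eilenberg's inequality \cite[2.10.25]{Fe},
\[
\int_V^*\HH^1(\varphi^{-1}(b))\,\d b\le C\,\HH^{k+1}(Y),
\]
then gives (ii).
\end{proof}

\subsection{Rectifiability}
We return to a space $X$ satisfying Assumption \ref{ass}. By Theorem \ref{thm:cks}, at almost every point of a chart Theorem \ref{thm:fibres} applies to all blow-ups. The passage from blow-ups back to $X$ is standard, and we include the argument.

\begin{lemma}\label{le:rect}
Let $(U,\varphi)$ be a chart of dimension $k$ and let $S\subset U$ be Borel. Assume that for $\mm$-a.e.\ $x\in S$ all blow-up maps $\hat\varphi$ at $x$ are injective. Then $S$ is $k$-rectifiable, and at $\mm$-a.e.\ $x\in S$ the only tangent of $X$ is $(\R^k,\|\cdot\|_x)$ with a multiple of the Lebesgue measure.
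\end{lemma}
\begin{proof}
The statement on tangents is case (i) of Theorem \ref{thm:fibres}. At a point $x$ as in the assumption we have
\[
\liminf_{y\to x}\frac{|\varphi(y)-\varphi(x)|}{\d(x,y)}>0.
\]
Indeed, suppose that the quotient tends to $0$ along $y_j\to x$. A blow-up at the scales $\d(x,y_j)$ would then contain a point at distance $1$ from the base point and in the same fibre.

Thus almost all of $S$ is covered by the relatively closed sets
\[
S_n:=\big\{x\in S:\ |\varphi(y)-\varphi(x)|\ge\d(x,y)/n\quad\forall y\in B_{1/n}(x)\big\},\qquad n\ge1.
\]
Cut $S_n$ into countably many Borel pieces of diameter less than $1/n$. On each piece $\varphi$ is bi-Lipschitz, and then $\mm\ll\HH^k$ there by \eqref{eq:dmr}.
\end{proof}

\begin{theorem}[Rectifiability and Lipschitz dimension]\label{thm:light}
Let $X$ be a $\CD(K,N)$ space with $N<\infty$, or more generally a space satisfying Assumption \ref{ass}. For a Borel set $S\subset X$ the following are equivalent:
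\begin{itemize}
\item[i)] $S$ is rectifiable;
\item[ii)] up to an $\mm$-null set, $S$ is a countable union of Borel sets of finite Lipschitz dimension.
\end{itemize}
In this case, at $\mm$-a.e.\ point of $S$ the space $X$ has a unique tangent, which is a finite dimensional normed space with a multiple of the Lebesgue measure.
\end{theorem}
\begin{proof}
Bi-Lipschitz embeddings are Lipschitz light, so (i) implies (ii).

For the remaining claims we may assume that $S$ lies in one chart $(U,\varphi)$ and that $f:S\to\R^n$ is Lipschitz light with constant $C$. Extend $f$ to a Lipschitz map on $X$. Almost every $x\in S$ is a density point of $S$, a point of differentiability of $f$, and a point at which Theorem \ref{thm:cks} holds. Fix such an $x$ and a blow-up $(Y,\hat\varphi)$ along scales $r_j$. By Lemma \ref{le:rect} and Theorem \ref{thm:fibres}, it suffices to show that a connected subset $T$ of a fibre of $\hat\varphi$ has at most one point.

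Let $y,y'\in T$ and $\eps>0$. Since $T$ is connected, there is an $\eps/2$-chain $y=y^0,\ldots,y^m=y'$ in $T$. By density and doubling, $\dist(x',S)=o(\d(x,x'))$ as $x'\to x$. Hence each $y^i$ is the limit of points $x^i_j\in S$ in the rescaled spaces. For large $j$ the points $x_j^0,\ldots,x_j^m$ form an $\eps r_j$-chain. By differentiability,
\[
\frac{f(x^i_j)-f(x)}{r_j}\longrightarrow Df(x)\,\hat\varphi(y^i),
\]
and this limit does not depend on $i$. So for large $j$ the image of the chain under $f$ has diameter at most $\eps r_j$. Definition \ref{def:light} gives $\d(x^0_j,x^m_j)\le C\eps r_j$, and in the limit $\d(y,y')\le C\eps$. As $\eps$ is arbitrary, $y=y'$.
\end{proof}

For instance, a Borel subset of a $\CD(K,N)$ space which embeds bi-Lipschitzly in a finite product of Euclidean spaces and inverse limits as in \cite{CK2} is rectifiable.

\begin{theorem}[Dimension gap]\label{thm:gap}
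Let $X$ satisfy Assumption \ref{ass} and let $(U,\varphi)$ be a chart of dimension $k$. Assume one of the following:
\begin{itemize}
\item[a)] $X$ is a $\CD(K,N)$ space with $N<k+1$;
\item[b)] for some $s<k+1$ we have
\[
0<\liminf_{r\downarrow0}\frac{\mm(B_r(x))}{r^s}\le\limsup_{r\downarrow0}\frac{\mm(B_r(x))}{r^s}<\infty\qquad\text{for $\mm$-a.e.\ }x\in U.
\]
\end{itemize}
Then $U$ is $k$-rectifiable, and at $\mm$-a.e.\ point of $U$ the tangent of $X$ is unique and is a $k$-dimensional normed space. In case (b), necessarily $s=k$.
\end{theorem}
\begin{proof}
In case (a) the Bishop--Gromov inequality passes to any blow-up $Y$, where it reads $\mm_Y(B_R(y))\le(R/r)^N\mm_Y(B_r(y))$ for all $y$ and $r<R$. Hence $Y$ has Hausdorff dimension at most $N$.

In case (b), almost all of $U$ is covered by the Borel sets
\[
U_n:=\{x\in U:\ r^s/n\le\mm(B_r(x))\le n\,r^s\quad\forall r<1/n\}.
\]
At a density point of $U_n$, every point of a blow-up $Y$ is a limit of points of $U_n$, as in the previous proof. So $Y$ is Ahlfors $s$-regular and has Hausdorff dimension $s$.

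In both cases $\HH^{k+1}(Y)=0$ for every blow-up at almost every point of $U$. This excludes alternative (ii) of Theorem \ref{thm:fibres}, and Lemma \ref{le:rect} applies. In case (b), a $k$-dimensional normed space then has Hausdorff dimension $s$, so $s=k$.
\end{proof}

\begin{remark}\label{rem:open}{\rm
The projections $\R^k\times S^1\to\R^k$ and $\R^{k+1}\to\R^k$ define ruled $\CD(0,k+1)$ spaces. So both types of nontrivial fibre allowed by Theorem \ref{thm:fibres} occur, and the exponent $k+1$ there cannot be raised. By Lemma \ref{le:rect}, the full rectifiability problem reduces to showing that alternative (ii) does not arise for blow-ups of a \emph{chart} on a set of positive measure. This requires more than the ruled structure, and we do not prove it.}
\end{remark}

\begin{thebibliography}{99}
\bibitem{BL} D.~Bate and S.~Li, \emph{Characterizations of rectifiable metric measure spaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).
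\bibitem{CES} I.~Caama\~no, S.~Eriksson-Bique and E.~Soultanis, \emph{Embeddability and rectifiability of Lipschitz differentiability spaces}, arXiv:2609.06700.
\bibitem{Ch} J.~Cheeger, \emph{Differentiability of Lipschitz functions on metric measure spaces}, Geom. Funct. Anal. 9 (1999).
\bibitem{CK1} J.~Cheeger and B.~Kleiner, \emph{Differentiability of Lipschitz maps from metric measure spaces to Banach spaces with the Radon--Nikod\'ym property}, Geom. Funct. Anal. 19 (2009).
\bibitem{CK2} J.~Cheeger and B.~Kleiner, \emph{Realization of metric spaces as inverse limits, and bilipschitz embedding in $L_1$}, Geom. Funct. Anal. 23 (2013).
\bibitem{CK3} J.~Cheeger and B.~Kleiner, \emph{Inverse limit spaces satisfying a Poincar\'e inequality}, Anal. Geom. Metr. Spaces 3 (2015).
\bibitem{CKS} J.~Cheeger, B.~Kleiner and A.~Schioppa, \emph{Infinitesimal structure of differentiability spaces, and metric differentiation}, Anal. Geom. Metr. Spaces 4 (2016); arXiv:1503.07348.
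\bibitem{Da} G.~C.~David, \emph{On the Lipschitz dimension of Cheeger--Kleiner}, Fund. Math. 253 (2021).
\bibitem{DK} G.~C.~David and B.~Kleiner, \emph{Rectifiability of planes and Alberti representations}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 19 (2019).
\bibitem{DMR} G.~De Philippis, A.~Marchese and F.~Rindler, \emph{On a conjecture of Cheeger}, in: Measure Theory in Non-Smooth Spaces, De Gruyter, 2017.
\bibitem{Fe} H.~Federer, \emph{Geometric Measure Theory}, Springer, 1969.
\bibitem{GMS} N.~Gigli, A.~Mondino and G.~Savar\'e, \emph{Convergence of pointed non-compact metric measure spaces and stability of Ricci curvature bounds and heat flows}, Proc. Lond. Math. Soc. 111 (2015).
\bibitem{La} T.~J.~Laakso, \emph{Ahlfors $Q$-regular spaces with arbitrary $Q>1$ admitting weak Poincar\'e inequality}, Geom. Funct. Anal. 10 (2000).
\bibitem{Li} S.~Li, \emph{The measure contraction property and rectifiability}, arXiv:2610.39083.
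\bibitem{LV} J.~Lott and C.~Villani, \emph{Ricci curvature for metric-measure spaces via optimal transport}, Ann. of Math. 169 (2009).
\bibitem{MMR} M.~Magnabosco, A.~Mondino and T.~Rossi, \emph{On the rectifiability of $\CD(K,N)$ and ${\sf MCP}(K,N)$ spaces with unique tangents}, arXiv:2505.01151.
\bibitem{MR} M.~Magnabosco and T.~Rossi, \emph{Sub-Finsler Carnot groups do not satisfy the curvature-dimension condition}, arXiv:2612.07494.
\bibitem{MN} A.~Mondino and A.~Naber, \emph{Structure theory of metric measure spaces with lower Ricci curvature bounds}, J. Eur. Math. Soc. 21 (2019).
\bibitem{MS} A.~Mondino and D.~Semola, \emph{Weak Laplacian bounds and minimal boundaries in non-smooth spaces with Ricci curvature lower bounds}, arXiv:2107.12344.
\bibitem{Ra1} T.~Rajala, \emph{Local Poincar\'e inequalities from stable curvature conditions on metric spaces}, Calc. Var. Partial Differential Equations 44 (2012).
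\bibitem{Ra2} T.~Rajala, \emph{Interpolated measures with bounded density in metric spaces satisfying the curvature-dimension conditions of Sturm}, J. Funct. Anal. 263 (2012).
\bibitem{St} K.-T.~Sturm, \emph{On the geometry of metric measure spaces I, II}, Acta Math. 196 (2006).
\bibitem{Vi} C.~Villani, \emph{Optimal Transport. Old and New}, Springer, 2009.
\end{thebibliography}

\end{document}
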